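\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}\newcommand{\de}{\delta}\newcommand{\la}{\lambda}
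\newcommand{\La}{\Lambda}\newcommand{\si}{\sigma}\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\TT}{\mathbb T}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dive}{\operatorname{div}}\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\mean}[1]{\langle#1\rangle}

\title[Flame fronts]{Flame fronts for the incompressible Euler equations in three dimensions: existence, instability, and the Michelson--Sivashinsky limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Darrieus--Landau--Markstein model of a premixed flame, in which an ideal incompressible gas crosses a free interface at a rate determined by its mean curvature. We prove local existence and uniqueness for any two densities, for periodic fronts of any slope, and for rotational data which need not satisfy any compatibility condition beyond the jump relations. We also show that the Darrieus--Landau instability occurs for the nonlinear system, and we justify the Michelson--Sivashinsky equation, with an error estimate, in the limit of weak thermal expansion. The proofs reduce the system to one equation on the front, whose principal part is a product of two parabolic operators.
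\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct solutions of the hydrodynamic model of a premixed flame in three space dimensions. The model is due to Darrieus \cite{Da}, Landau \cite{La}, and Markstein \cite{Mar}, and it underlies the physical theory of wrinkled flames. Its main predictions rest on normal modes, formal expansions, and computation. We solve the initial value problem and then prove two of these predictions for the full system.

A surface $\Ga(t)$, the flame front, separates the fresh gas in $\Om^-(t)$ from the burnt gas in $\Om^+(t)$. The equations are
\begin{subequations}\label{flame}
\begin{alignat}{2}
\rho_\pm(\partial_t u^\pm+u^\pm\cdot\nabla u^\pm)+\nabla p^\pm&=0,\quad \dive u^\pm=0 &\qquad&\text{in }\Om^\pm(t),\label{euler}\\
\rho_\pm(u^\pm\cdot n-V)&=m&&\text{on }\Ga(t),\label{mass}\\
m(u^+-u^-)+(p^+-p^-)n&=0&&\text{on }\Ga(t),\label{momentum}\\
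m&=M(\cH)&&\text{on }\Ga(t).\label{law}
\end{alignat}
\end{subequations}
Here $u^\pm$ and $p^\pm$ are the velocities and the pressures, and the densities $\rho_\pm$ are positive constants. The unit normal $n$ points into the burnt gas, $V$ is the speed of $\Ga(t)$ in the direction $n$, and $\cH=\dive n$ is the mean curvature. The equations \eqref{mass} and \eqref{momentum} are the Rankine--Hugoniot conditions, with $m>0$ the mass burnt per unit area and time. The smooth function $M$ is given. Darrieus and Landau took it constant, and Markstein took it affine and increasing. With
\[
\nu=\frac1{\rho_+}-\frac1{\rho_-},
\]
which is positive for a flame, the jump conditions give
\begin{equation}\label{jump}
u^+=u^-+\nu mn,\qquad p^+=p^--\nu m^2 .
\end{equation}

Set $m_0=M(0)$ and $\mu=M'(0)$. A small disturbance $e^{\ga t+i\xi\cdot x'}$ of a planar front, with $\xi\ne0$, obeys Markstein's dispersion relation
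\begin{equation}\label{dispersion}
P(\ga,\xi):=(\rho_++\rho_-)\ga^2+2(m_0|\xi|+\mu|\xi|^2)\ga+\frac{2m_0\mu}{\rho_+}|\xi|^3-\nu m_0^2|\xi|^2=0 .
\end{equation}
If $\nu>0$ and $\mu\le0$, the growth rates are unbounded and the linearized problem is ill-posed. If $\mu>0$, only long waves grow. Pelc\'e and Clavin \cite{PC} and Matalon and Matkowsky \cite{MM} derived refined burning laws by matched asymptotics. For nearly equal densities, Sivashinsky \cite{Si} formally reduced the motion of the front to
\begin{equation}\label{MS}
\partial_\tau f+\tfrac12|\bn f|^2=\ell\Delta f+\tfrac12\La f,\qquad \La=(-\Delta)^{1/2},
\end{equation}
where $\bn$ and $\Delta$ act in the two horizontal variables. This is the Michelson--Sivashinsky equation \cite{MS}. Further formal reductions are given in \cite{Fr,JEK}.

The rigorous works known to us concern other models. They treat scalar equations for the front \cite{AHW}, fronts driven by diffusion without hydrodynamics \cite{BHL}, or fronts carried by a prescribed flow \cite{XYR}. The closest existence theorems are those of Majda for compressible shock fronts \cite{Maj}, of Pr\"uss and Shimizu for viscous flows with phase transitions \cite{PS}, and of Antontsev, Kazhikhov, and Monakhov for an ideal fluid entering a fixed domain \cite{AKM}. The theory of the free-boundary Euler equations, for which we refer to \cite{CS,SZ,DK,IPTT,HLY,KT}, deals with boundaries that the fluid does not cross. We are not aware of an earlier solution of the initial value problem for \eqref{flame} with $\rho_+\neq\rho_-$, of a proof of its nonlinear instability, or of an estimate comparing \eqref{flame} with \eqref{MS}.

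Our aim is to supply these three results. We follow the scheme which Disconzi and Kukavica \cite{DK} used for a fluid with surface tension. In that scheme the pressure is estimated through elliptic problems in Lagrangian coordinates, the condition involving the mean curvature makes the interface smoother than the flow, and the Cauchy invariance recovers the velocity from its normal trace. In our setting, \eqref{law} yields two derivatives on the front, and the Cauchy invariance controls the fresh gas.

The burnt gas needs a further idea, since the front creates vorticity \cite{Ha} which in general does not match the initial one. We label each particle by the place where it burnt and by the time elapsed since then. The transport operator then has constant coefficients, and the jump of the vorticity lies on a coordinate plane. As in the theory of vortex patches \cite{Ch}, we propagate regularity only in the tangential directions, using Dong's estimates for laminates \cite{Do}. As in \cite{EM}, the pressure gradient depends on the Lagrangian map without loss of derivatives.

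The paper is organized as follows. Section~\ref{sec_main} introduces the coordinates and states the results, and Section~\ref{sec_aux} collects linear estimates. Section~\ref{sec_fresh} treats the fresh gas, while Sections~\ref{sec_pressure} and~\ref{sec_burnt} treat the burnt gas. In Section~\ref{sec_front} we derive and factor the equation of the front. The last three sections contain the proofs of the theorems.

\section{The system in Lagrangian coordinates and the main results}\label{sec_main}

We work in the channel $\TT^2\times\RR$, where $\TT^2=(\RR/2\pi\ZZ)^2$, with
\[
\Om^\pm(t)=\{\pm(x_3-h(t,x'))>0\},\qquad N=(-\bn h,1),\qquad n=\frac{N}{|N|},\qquad \cH=-\bn\cdot\frac{\bn h}{|N|}.
\]
The velocities and the pressures are periodic in $x'$. The channel is closed on the burnt side, that is,
\begin{equation}\label{closed}
\int_{\Ga(t)}u^+\cdot n=0 .
\end{equation}

\begin{notation}
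We set $\Om^\pm=\{\pm x_3>0\}$ and $\Ga=\{x_3=0\}$. The horizontal part of a vector $g$ is $g'$, the index $i$ in $\partial_i$ takes the values $1,2$, and the subscript $t$ denotes a time derivative. We write $\mean f$ for the mean over $\TT^2$ and $\Pi f=f-\mean f$. The vectors $Z_i=e_i+\partial_ih\,e_3$ are tangent to the front, and
\[
j=|N|M(\cH).
\]
The subscript $0$ on an unknown refers to the initial time, and $\de$ denotes the difference of two values of a quantity.
\end{notation}

We call the data $(h_0,u_0^\pm)$ \emph{admissible} if they are smooth with all derivatives bounded, the fields $u_0^\pm$ are bounded and divergence-free, \eqref{closed} and the first relation in \eqref{jump} hold, and
\begin{equation}\label{sign}
M(\cH_0)>0,\qquad M'(\cH_0)>0\qquad\text{on }\TT^2 .
\end{equation}
Any $h_0$ satisfying \eqref{sign} is allowed, and so is any divergence-free $u_0^-$ of this regularity after a multiple of $e_3$ is added to it. One takes for $u_0^+$ a divergence-free extension of the boundary values \eqref{jump}, which we denote by $g_0$. The initial value $h_1$ of $h_t$ is determined by \eqref{mass}.

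In the fresh gas we use the map $\Theta(t,x)=(x',x_3+h)$ and the velocity $U=u^-\circ\Theta$, defined in $\Om^-$. For the burnt gas we first fix a smooth bi-Lipschitz diffeomorphism $\eta_0\colon\overline{\Om^+}\to\overline{\Om^+(0)}$, with bounded derivatives, such that
\begin{equation}\label{eta0}
\eta_0=(x',h_0),\qquad \partial_3\eta_0=g_0-h_1e_3\qquad\text{on }\Ga .
\end{equation}
Namely, let $\Phi$ be the flow of $(1-\chi(x_3))e_3+\chi(x_3)(g_0',j_0/\rho_+)$, where $0\le\chi\le1$ is a fixed cutoff with $\chi(0)=1$, and set $\eta_0(x)=\Theta_0(\Phi_{x_3}(x',0))$. We then define $\eta$ and $v$ in $\Om^+$ by
\begin{equation}\label{eta}
D\eta=v=u^+\circ\eta,\qquad \eta|_\Ga=(x',h),\qquad\eta|_{t=0}=\eta_0,\qquad\text{where }D=\partial_t+\partial_3 .
\end{equation}
For $x_3<t$, the point $\eta(t,x)$ is the position of the particle which burnt at time $t-x_3$ above $x'$.

\begin{notation}
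H\"older exponents are positive and are never integers. We write $|\cdot|_\si$ for the norm of $C^\si(\TT^2)$ or of $C^\si(\overline{\Om^-})$, normalized so as to increase with $\si$. In $\Om^+$ we use
\[
\norm f_\si=\operatorname*{ess\,sup}_{x_3>0}|f(\cdot,x_3)|_\si,\qquad \norm f_{\si,*}=\norm f_\si+\norm{\partial_3f}_{\si-1}\quad(\si>1).
\]
All of these are algebra norms. For functions of time they include the essential supremum over the time interval, unless a time is indicated.
\end{notation}

We say that a solution of \eqref{flame}, \eqref{closed} is \emph{of class $s$} if $m>0$, the field $u^+$ is bounded and Lipschitz in $(t,x)$, and
\begin{equation}\label{class}
|\bn h|_{s+2}+|h_t|_{s+2}+|h_{tt}|_s+|U|_{s+1}+|U_t|_s+\norm{\nabla\eta}_{s-1}+\norm v_{s,*}<\infty .
\end{equation}
The equations \eqref{euler} then hold almost everywhere. We fix any non-integer $s>2$ and state our main result.

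\begin{theorem}\label{T1}
Let $\rho_\pm>0$, and let $(h_0,u_0^\pm)$ be admissible. Then there exists $T>0$ such that \eqref{flame}, \eqref{closed} has a solution of class $s$ on $[0,T]$ with these data. It is unique in this class, up to the addition of a function of time to the pressures.
\end{theorem}

The planar flame is the solution $h=-m_0t/\rho_+$, $u^+=0$, $u^-=-\nu m_0e_3$. Suppose that $m_0,\mu>0$. Then \eqref{dispersion} has a positive root for some $\xi\in\ZZ^2\setminus\{0\}$ exactly when $\rho_+\nu m_0>2\mu$.

\begin{theorem}\label{T2}
Assume that $m_0,\mu>0$ and $\rho_+\nu m_0>2\mu$. Let $\ga>0$ be the largest real root of \eqref{dispersion} over $\ZZ^2\setminus\{0\}$, attained at $\xi_0$. Then there is a solution of class $s$ on an interval $(-\infty,T_*]$ such that
\begin{gather*}
\big|h(t)+m_0t/\rho_+-e^{\ga t}\cos(\xi_0\cdot x')\big|_{s+3}\le Ce^{2\ga t},\\
|U(t)+\nu m_0e_3|_{s+1}+\norm{v(t)}_{s,*}\le Ce^{\ga t}.
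\end{gather*}
\end{theorem}

Thus there are solutions which start arbitrarily close to the planar flame and develop wrinkles of a fixed amplitude. The last statement concerns weak expansion, in a channel whose width is of the order of $1/\ep$ Markstein lengths.

\begin{theorem}\label{T3}
Let $\ell,\tau_0>0$, and let $f$ be a smooth solution of \eqref{MS} on $[0,\tau_0]\times\TT^2$. Set
\[
\rho_-=1,\qquad\rho_+=(1+\ep)^{-1},\qquad M(\cH)=1+\ep\ell\cH .
\]
Consider admissible data such that $h_0=\ep f(0)$, the field $u_0^-$ is the gradient of a function on $\Om^-(0)$, and $\ep^{-2}u_0^+$ and each of its derivatives are bounded uniformly in $\ep$. Then, for all small $\ep>0$, there is a solution of class $s$ on $[0,\tau_0/\ep]$ with these data, and
\begin{equation}\label{MSerror}
\sup_{0\le t\le\tau_0/\ep}\big|h(t)+(1+\ep)t-\ep f(\ep t)\big|_{s+3}\le C\ep^2 .
\end{equation}
\end{theorem}

Neither $f$ nor $\tau_0$ is assumed small. We point out that the time in Theorem~\ref{T1} may depend on $s$, and that we do not treat the laws of \cite{PC,MM} in which $m$ also depends on the rate of strain.

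\section{Auxiliary results}\label{sec_aux}

We say that a divergence-free field $F$ in $\Om^\pm$ has \emph{zero flux} if $\mean{F_3(\cdot,x_3)}=0$ for almost every $x_3$.

\begin{lemma}\label{L_ell}
Let $B$ be a bounded, symmetric, uniformly positive matrix field.

\noindent(i) Let $\norm B_\si$, $\norm F_\si$, and $|\bn\pi|_\si$ be finite. There is a function $q$ in $\Om^+$ such that $q|_\Ga=\pi$, the field $B\nabla q+F$ is divergence-free with zero flux, and
\[
\norm{\nabla q}_\si\le C(\norm F_\si+|\bn\pi|_\si).
\]

\noindent(ii) Let $|B|_\si$ and $|F|_\si$ be finite. There is a function $q$ in $\Om^-$ such that $\mean{q|_\Ga}=0$, the field $B\nabla q+F$ is divergence-free and tangent to $\Ga$, and $|\nabla q|_\si\le C|F|_\si$.

In both cases $q$ is unique among functions whose gradient is uniformly locally square integrable. The solution operator depends smoothly on $B$, in the indicated norm.
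\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L_ell}]
Subtracting $\pi(x')$, we may assume that $\pi=0$. Suppose first that $F$ is supported in a slab of unit height. The Lax--Milgram lemma gives a solution with $\nabla q\in L^2$, and test functions depending only on $x_3$ show that the flux is zero.

Let $E(z)$ be the integral of $B\nabla q\cdot\nabla q$ over the part of $\Om^\pm$ which the section $\{x_3=z\}$ separates from the slab. Since the flux is zero, the Poincar\'e inequality on $\TT^2$ gives
\[
E(z)=\Big|\int_{\{x_3=z\}}(\Pi q)(B\nabla q)_3\Big|\le C|E'(z)| .
\]
Hence $\nabla q$ decays exponentially away from the slab. Summing over slabs, we obtain for every bounded $F$ a solution whose gradient is bounded in $L^2$ of each unit slab by $C\norm F_{L^\infty}$. The same inequality shows that the energy of a nonzero solution with $F=0$ grows exponentially, which proves uniqueness.

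Part (ii) now follows from the local Schauder estimates. For (i) we use the following interior estimate of Dong \cite{Do}. Let $0<\si<1$, and let $B$ and $F$ be bounded, measurable in $x_3$, and uniformly $C^\si$ in $x'$. If $\dive(B\nabla q+F)=0$, then $\bn q$ and $(B\nabla q+F)_3$ are locally $C^\si$, with norms controlled by $\norm F_\si$ and the local $L^2$ norm of $\nabla q$. Odd reflection of $q$ preserves the hypotheses, so the estimate holds up to $\Ga$. This gives (i) for $\si<1$, and tangential difference quotients give it for larger $\si$. The smooth dependence on $B$ follows from a Neumann series.
\end{proof}

\begin{lemma}\label{L_par}
Let $\cK$ be a classical pseudodifferential operator on $\TT^2$ of order $d\in\{1,2\}$, whose principal symbol has real part at least $c|\xi|^d$, with $c>0$. For $T\le1$, the problem $z_t+\cK z=F$, $z(0)=0$ has a unique solution on $[0,T]$ with
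\[
|z|_{\si+d}+|z_t|_\si\le C|F|_\si .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L_par}]
This is the usual maximal regularity in H\"older spaces \cite{Lu}, and we recall the argument. The parametrix of $\la+\cK$ has an error $O(|\la|^{-1/d})$ in $C^\si$ when $\operatorname{Re}\la$ is large. Thus $-\cK$ is sectorial in each $C^\si$, with domain $C^{\si+d}$. By interpolation, $|\cK e^{-t\cK}F|_{\si\pm\vartheta d}\le Ct^{-1\mp\vartheta}|F|_\si$ for small $\vartheta>0$. If $\Delta_l$, $l\ge0$, are the Littlewood--Paley projections, we get
\[
\norm{\Delta_l\cK e^{-t\cK}F}_{L^\infty}\le C2^{-l\si}\,t^{-1}\min_\pm(2^{dl}t)^{\pm\vartheta}\,|F|_\si .
\]
The statement follows by inserting this in Duhamel's formula.
\end{proof}

For $\cK=\La^d$ we also use the standard kernel bound
\begin{equation}\label{kernel}
\norm{e^{-t\La^d}\Delta_l\Pi F}_{L^\infty}\le Ce^{-c2^{dl}t}\norm{\Delta_lF}_{L^\infty},\qquad t\ge0 .
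\end{equation}
It gives Lemma~\ref{L_par} for functions of mean zero on time intervals of any length, and with any weight $e^{-Kt}$, $K\ge0$, in the norms.

Finally, the solution of $Df=F$, $f|_{t=0}=f_0$, $f|_\Ga=f_b$ is
\begin{equation}\label{char}
f(t,x_3)=\int_0^{\min(t,x_3)}F(t-r,x_3-r)\,dr+
\begin{cases}f_b(t-x_3),&x_3<t,\\ f_0(x_3-t),&x_3>t,\end{cases}
\end{equation}
so that
\begin{equation}\label{transport}
\norm{f(t)}_\si\le\norm{f_0}_\si+\sup_{r\le t}|f_b(r)|_\si+\int_0^t\norm{F(r)}_\si\,dr .
\end{equation}
If $f_b(0)=f_0|_\Ga$, then $\partial_3f$ is given by \eqref{char} with the data $\partial_3F$, $\partial_3f_0$, and $F|_\Ga-\partial_tf_b$. Boundary values of derivatives are always understood in this sense.

\section{Div-curl estimates and the Cauchy invariance}\label{sec_fresh}

From here on, $\si>1$. Set $A=(\nabla\Theta)^{-1}$, so that $AU=(U',U\cdot N)$. Given functions $h$ and $w$ on $\TT^2$ and a vector field $\be$ in $\Om^-$, we define
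\begin{equation}\label{U}
U=A^T(\be+\nabla\phi),\qquad\dive(AU)=0,\qquad U\cdot N|_\Ga=w,\qquad\psi=\phi|_\Ga,\quad\mean\psi=0 .
\end{equation}
This is Lemma~\ref{L_ell}(ii) with $B=AA^T$ and $F=B\be-we_3$.

\begin{lemma}\label{L_divcurl}
The map $(\bn h,w,\be)\mapsto(U,\psi)$ is smooth from $C^\si\times C^\si\times C^\si$ to $C^\si\times C^{\si+1}$. Moreover, $U\in C^{\si+1}$ is a smooth function of $\bn h,w\in C^{\si+1}$ and of $\be$, in the norm $|\be|_\si+|\curl\be|_\si$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L_divcurl}]
The first statement follows from Lemma~\ref{L_ell}. Let $\be^\flat$ be the field \eqref{U} for $h=w=0$. It is divergence-free and tangent to $\Ga$, and it has the same curl as $\be$. The div-curl inequality in H\"older spaces gives $|\be^\flat|_{\si+1}\le C(|\be|_\si+|\curl\be|_\si)$. Replacing $\be$ by $\be^\flat$ does not change $U$, so we may apply the first statement with $\si+1$.
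\end{proof}

For time dependent arguments, the chain rule and the first statement bound $|U_t|_\si+|\psi_t|_{\si+1}$ in terms of $|\bn h_t|_\si$, $|w_t|_\si$, and $|\be_t|_\si$. (One differentiates in a H\"older space with a slightly smaller exponent and estimates the resulting formula.)

Set $W=AU-h_te_3$ and $\al=\nabla\Theta^TU$. Then $\dive W=0$, the material derivative in $\Om^-$ is $\partial_t+W\cdot\nabla$, and
\[
\nabla\Theta^T(U_t+W\cdot\nabla U)=\al_t-W\times\curl\al+\nabla\big(\tfrac12|U|^2-h_tU_3\big).
\]
Therefore the Euler equations hold in the fresh gas provided that
\begin{equation}\label{beta}
\be_t=W\times\curl\be,\qquad p^-\circ\Theta=-\rho_-\big(\phi_t+\tfrac12|U|^2-h_tU_3\big).
\end{equation}
Conversely, every solution has this form with $\be=\be_0+\int_0^tW\times\curl\al$ and $\be_0=\al(0)$, up to a function of time in the pressure.

Put $\be_1=W_0\times\curl\be_0$ and $[\zeta]_\si=|\zeta_t|_\si+|\curl\zeta|_\si$.

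\begin{lemma}\label{L_cauchy}
Let $W$ be a divergence-free field with $W(0)=W_0$, $W_3|_\Ga>0$, and $|W|_{\si+1}+|W_t|_\si\le L$ on $[0,T]$, where $T\le1$. Then $\hat\be_t=W\times\curl\hat\be$, $\hat\be(0)=\be_0$ has a unique solution, and
\[
[\hat\be-\be_0-t\be_1]_\si\le C_LT .
\]
For two such fields, one of which gives $|\curl\hat\be|_{\si+1}\le L$, we have
\[
[\de\hat\be]_\si\le C_LT(|\de W|_{\si+1}+|\de W_t|_\si).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L_cauchy}]
Let $\Psi$ be the flow of $W$. Since $W_3|_\Ga>0$, backward trajectories remain in $\overline{\Om^-}$. Hence the Cauchy invariance $\omega(t,\Psi_t)=\nabla\Psi_t\curl\be_0$ defines $\omega$ in all of $\Om^-$. This field is divergence-free and is the unique solution of
\[
\omega_t+W\cdot\nabla\omega=\omega\cdot\nabla W,\qquad\text{that is,}\qquad\omega_t=\curl(W\times\omega),
\]
with its initial value. Thus $\hat\be=\be_0+\int_0^tW\times\omega$. The H\"older estimate for the transport equation gives $|\omega-\omega_0|_\si\le C_LT$, since $\omega_0$ is smooth, and $|\de\omega|_\si\le C_LT|\de W|_{\si+1}$. It remains to use $|W-W_0|_\si\le LT$ and $|\de W|_\si\le T|\de W_t|_\si$.
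\end{proof}

The conditions \eqref{mass}--\eqref{law} now state that
\begin{equation}\label{w}
w=h_t+j/\rho_-
\end{equation}
and that the velocity and the pressure of the burnt gas on the front are
\begin{equation}\label{gpi}
g=U|_\Ga+\frac{\nu jN}{|N|^2},\qquad
\pi=-\rho_-\big(\psi_t+\tfrac12|U|^2-h_tU_3\big)\big|_\Ga-\frac{\nu j^2}{|N|^2}.
\end{equation}

\section{Pressure estimates}\label{sec_pressure}

In this section the time is fixed. We consider maps $\eta$ with $\eta|_\Ga=(x',h)$ and
\begin{equation}\label{near}
\norm{\nabla\eta-\nabla\eta_0}_{\si-1}+|\bn h-\bn h_0|_\si\le c_0 ,
\end{equation}
where $c_0$ is small. The lift of such a map to $\RR^2\times[0,\infty)$ is a small Lipschitz perturbation of a bi-Lipschitz map, and hence is bi-Lipschitz. By invariance of domain, $\eta$ maps $\Om^+$ onto the region above the graph of $h$. For two such maps we write
\[
\de\cD=\norm{\de\nabla\eta}_{\si-1}+|\de\bn h|_\si .
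\]

Let $a=(\nabla\eta)^{-1}$ and $J=\det\nabla\eta$, and denote by $\nabla_\eta$, $\dive_\eta$, and $\curl_\eta$ the Eulerian operators written in the variable $x$. We set $\cS(F,\pi)=\nabla_\eta q$, where $q|_\Ga=\pi$ and $Ja(\nabla_\eta q+F)$ is divergence-free with zero flux. By Lemma~\ref{L_ell}(i),
\begin{equation}\label{S}
\norm{\cS(F,\pi)}_{\si-1}\le C(\norm F_{\si-1}+|\bn\pi|_{\si-1}),
\end{equation}
and $\cS$ is a Lipschitz function of $\nabla\eta$ in the corresponding operator norm. Define
\begin{gather*}
F(v,\tilde v)=v\cdot\nabla_\eta\tilde v-v\dive_\eta\tilde v,\\
\cG_\eta\pi=\cS(0,\pi),\qquad\cQ_\eta(v,\tilde v)=\cS(\rho_+F(v,\tilde v),0).
\end{gather*}
We have the identities
\begin{align}
\dive_\eta F(v,\tilde v)&=\tr(\nabla_\eta v\nabla_\eta\tilde v)-\dive_\eta v\dive_\eta\tilde v,\label{null}\\
F(v,\tilde v)-F(\tilde v,v)&=\curl_\eta(\tilde v\times v).\label{curl}
\end{align}
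A curl is divergence-free and has zero flux, so $\cQ_\eta$ is symmetric.

For a solution of \eqref{flame}, \eqref{closed}, the field $\nabla p^++\rho_+u^+\cdot\nabla u^+=-\rho_+\partial_tu^+$ is divergence-free with zero flux. Hence $G=\nabla p^+\circ\eta$ is given by
\begin{equation}\label{G}
G=\cG_\eta\pi+\cQ_\eta(v,v).
\end{equation}
The next statement shows that $G$ has one more derivative than the coefficients of the elliptic problem.

\begin{proposition}\label{P_pressure}
Under the assumption \eqref{near}, we have
\begin{align}
\norm{\cG_\eta\pi}_{\si,*}&\le C|\bn\pi|_\si,\label{G1}\\
\norm{\cQ_\eta(v,\tilde v)}_{\si,*}&\le C\big(\norm v_\si\norm{\tilde v}_{\si,*}+\norm v_{\si,*}\norm{\tilde v}_\si\big).\label{G2}
\end{align}
The same bounds hold for the differences $\de\cG_\eta$ and $\de\cQ_\eta$, with the additional factor $\de\cD$. Also,
\begin{equation}\label{G3}
\norm{\cQ_{\eta_0}(v,v_0)}_\si\le C\norm v_\si .
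\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P_pressure}]
Let $G=\cG_\eta\pi+\cQ_\eta(v,\tilde v)$. The inequality \eqref{S} bounds $\norm G_{\si-1}$. In \eqref{null} the terms containing both $\partial_3v$ and $\partial_3\tilde v$ cancel, so $\norm{\dive_\eta G}_{\si-1}$ is bounded by the right side of \eqref{G2}. By $H^2$ regularity for the Laplacian in the physical domain, the symmetric matrix $\nabla_\eta G$ is uniformly locally square integrable.

Regard $Z_i$ as a function in $\Om^+$ which does not depend on $x_3$. By symmetry,
\begin{equation}\label{ZG}
Z_i\cdot\nabla_\eta G=\nabla_\eta(Z_i\cdot G)-(\nabla_\eta Z_i)^TG .
\end{equation}
Together with \eqref{curl}, this gives $\nabla_\eta(Z_i\cdot G)+F_i=\curl_\eta(G\times Z_i)$, where
\[
F_i=-(\nabla_\eta Z_i)^TG-Z_i\dive_\eta G-F(G,Z_i).
\]
Since $Z_i\cdot G=\partial_i\pi$ on $\Ga$, the uniqueness in Lemma~\ref{L_ell} implies
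\[
\nabla_\eta(Z_i\cdot G)=\cS(F_i,\partial_i\pi).
\]
We have already bounded $\norm{F_i}_{\si-1}$, so \eqref{S} and \eqref{ZG} bound $\norm{Z_i\cdot\nabla_\eta G}_{\si-1}$. A symmetric $3\times3$ matrix is determined by its trace and by its action on $Z_1$ and $Z_2$. We thus obtain $\norm{\nabla G}_{\si-1}$, which proves \eqref{G1} and \eqref{G2}.

The resulting formula for $\nabla G$ involves only $\cS$ and products with smooth functions of $\nabla\eta$, $\bn h$, and $\bn{}^2h$. This gives the bounds on the differences. Finally, $\eta_0$ and $v_0$ are smooth, and $F(v,v_0)$ contains no derivative of $v$. Hence \eqref{G3} is Lemma~\ref{L_ell}(i) with the exponent $\si$.
\end{proof}

\begin{remark}
The proposition applies in particular with $\eta_0=\operatorname{id}$ and $h_0=0$. If the quantity $\cD=\norm{\nabla\eta-I}_{s-1}+|\bn h|_s$ is small, it shows that $G=\nabla e^{-x_3\La}\pi+G_1$, where
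\begin{equation}\label{flat}
\begin{aligned}
\norm{G_1}_{s,*}&\le C\big(\cD|\bn\pi|_s+\norm v_{s,*}^2\big),\\
\norm{\de G_1}_{s,*}&\le C\big((|\bn\pi|_s+\norm v_{s,*}^2)\de\cD+\cD|\bn\de\pi|_s+\norm v_{s,*}\norm{\de v}_{s,*}\big).
\end{aligned}
\end{equation}
In the second line, each norm without $\de$ stands for the larger of its two values.
\end{remark}

\section{Estimates for the flow of the burnt gas}\label{sec_burnt}

Given $(h,g,\pi)$, we now solve
\begin{equation}\label{burnt}
D\eta=v,\quad\rho_+Dv=-G,\qquad(\eta,v)|_\Ga=((x',h),g),\qquad(\eta,v)|_{t=0}=(\eta_0,v_0),
\end{equation}
with $G$ as in \eqref{G}. Incompressibility is not imposed at this stage.

For a field $v$ with $v|_\Ga=g$, we define $\eta$ by the first equation and $\hat v$ by $\rho_+D\hat v=-G$, with the data in \eqref{burnt}. Solutions are the fixed points of $v\mapsto\hat v$. By \eqref{char},
\begin{equation}\label{derivatives}
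\begin{aligned}
D\nabla\eta&=\nabla v,&\nabla\eta|_\Ga&=(Z_1,Z_2,g-h_te_3),\\
\rho_+D\partial_3\hat v&=-\partial_3G,\qquad&\partial_3\hat v|_\Ga&=-g_t-G|_\Ga/\rho_+ .
\end{aligned}
\end{equation}

Let $\La^\pm$ be the nonnegative Dirichlet--Neumann operators of $\Om^\pm(0)$. That is, $\La^\pm\pi=\mp N_0\cdot\nabla q$ on the initial front, where $q$ is the bounded harmonic extension of $\pi$. Put $Q_0=N_0\cdot\cQ_{\eta_0}(v_0,v_0)|_\Ga$, which is a smooth function.

\begin{proposition}\label{P_burnt}
Assume that $(h,h_t,g)=(h_0,h_1,g_0)$ at $t=0$ and that
\begin{equation}\label{data}
|h_t|_{\si+1}+|h_{tt}|_\si+|g_t|_\si+|\bn\pi|_\si\le L .
\end{equation}
If $R$ is large and $T$ is then small, depending on $L$, the problem \eqref{burnt} has a unique solution on $[0,T]$ with
\begin{equation}\label{set}
\norm{v-v_0}_\si\le T^{1/2},\qquad\norm v_{\si,*}\le R .
\end{equation}
It satisfies \eqref{set} with the right sides halved, and $\norm{\nabla\eta-\nabla\eta_0}_{\si-1}\le CT$. Moreover,
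\begin{equation}\label{Err}
N\cdot G|_\Ga=-\La^+\pi+Q_0+E,\qquad|E|_\si\le CT^{1/2},\qquad|\de E|_\si\le CT^{1/2}\de L ,
\end{equation}
where $\de L$ is the left side of \eqref{data} evaluated on the difference of two sets of data.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P_burnt}]
Let $v$ and $\tilde v$ satisfy \eqref{set}, possibly for different data, and set
\[
d=\norm{\de v}_\si+T^{1/2}\norm{\de v}_{\si,*}.
\]
By \eqref{eta0}, the boundary value of $\nabla\eta-\nabla\eta_0$ vanishes at $t=0$. Thus \eqref{transport} and \eqref{derivatives} show that the left side of \eqref{near} is at most $C_RT$, and that
\begin{equation}\label{dD}
\de\cD\le C(T\de L+T^{1/2}d).
\end{equation}
Proposition~\ref{P_pressure} then gives
\begin{equation}\label{crude}
\norm G_{\si,*}\le C_R,\qquad\norm{\de G}_{\si,*}\le C_R(\de L+T^{-1/2}d).
\end{equation}

The trace of $G$ enters \eqref{derivatives} without a time integral, so we need a better bound for it. By symmetry,
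\begin{align*}
\cQ_\eta(v,v)-\cQ_\eta(\tilde v,\tilde v)
&=2\cQ_{\eta_0}(\de v,v_0)+\cQ_{\eta_0}(\de v,v+\tilde v-2v_0)\\
&\quad+(\cQ_\eta-\cQ_{\eta_0})(\de v,v+\tilde v).
\end{align*}
Each term is bounded by $C_Rd$ in the norm $\norm\cdot_\si$. For the first we use \eqref{G3}, for the second \eqref{G2} and \eqref{set}, and for the third the bound on $\de\cQ_\eta$. Estimating the change of $\eta$ by \eqref{dD}, we obtain
\begin{equation}\label{fine}
\norm{\de G-\cG_{\eta_0}\de\pi}_\si\le C_R(d+T\de L).
\end{equation}
The same computation with $\tilde v=v_0$ gives
\begin{equation}\label{fine0}
\norm{G-\cG_{\eta_0}\pi-\cQ_{\eta_0}(v_0,v_0)}_\si\le C_RT^{1/2}.
\end{equation}

We now apply \eqref{transport} to $\hat v-v_0$ and to $\partial_3\hat v$. By \eqref{crude} and \eqref{fine0},
\[
\norm{\hat v-v_0}_\si\le C_RT,\qquad\norm{\hat v}_{\si,*}\le C_1+C_RT^{1/2},
\]
where $C_1$ does not depend on $R$. For $R\geq4C_1$ and $T$ small, $\hat v$ therefore satisfies \eqref{set} with the right sides halved. In the same way, \eqref{crude} and \eqref{fine} give
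\[
\norm{\de\hat v}_\si\le C_R(T\de L+T^{1/2}d),\qquad\norm{\de\hat v}_{\si,*}\le C_R(\de L+d).
\]
The distance between the images is thus at most $C_RT^{1/2}(\de L+d)$. For fixed data the map is a contraction, and for different data the fixed points satisfy $d\le CT^{1/2}\de L$. Since $N_0\cdot\cG_{\eta_0}\pi|_\Ga=-\La^+\pi$, the bounds \eqref{Err} follow from \eqref{fine} and \eqref{fine0}.
\end{proof}

\section{The equation of the front}\label{sec_front}

\subsection{Reduction to the front}
Assume \eqref{w} and \eqref{gpi}, and set
\begin{equation}\label{y}
y=N\cdot g=w+\nu j=h_t+j/\rho_+ .
\end{equation}
We define
\begin{equation}\label{R}
\cR=\rho_+\big(y_t+g'\cdot\bn h_t+N\cdot(g'\cdot\bn)g\big)-j\,\bn\cdot g'+N\cdot G|_\Ga .
\end{equation}

\begin{lemma}\label{L_reduction}
Suppose that \eqref{U}--\eqref{gpi} and \eqref{burnt} hold, with the regularity \eqref{class}, with $j>0$, and with $\eta$ as in Section~\ref{sec_pressure}. Then $\mean\cR=\rho_+\partial_t\mean y$. If $\cR=0$ and $\mean y=0$, these quantities define a solution of \eqref{flame}, \eqref{closed} of class $s$. Conversely, such a solution satisfies $\cR=0$.
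\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L_reduction}]
The third row of $Ja$ is $\partial_1\eta\times\partial_2\eta$. Its product with $F(v,v)$ equals
\[
-v\cdot(\partial_1v\times\partial_2\eta+\partial_1\eta\times\partial_2v).
\]
This expression is continuous up to $\Ga$, where its value is $N\cdot(g'\cdot\bn)g-y\bn\cdot g'$. The zero flux condition and \eqref{y} therefore give
\[
\mean\cR=\rho_+\mean{y_t+g'\cdot\bn h_t+h_t\bn\cdot g'}=\rho_+\partial_t\mean y .
\]

By \eqref{burnt}, the field $u^+=v\circ\eta^{-1}$ is Lipschitz in $(t,x)$. All the equations in \eqref{flame} hold by construction, except for $\dive u^+=0$. Let $S=\nabla v\,a$ and $e=\tr S$. From \eqref{derivatives} and \eqref{null}, along almost every characteristic of $D$,
\[
De=-\rho_+^{-1}\dive_\eta G-\tr S^2=-e^2 .
\]
Also, $e=0$ at $t=0$. On $\Ga$ we have $\partial_3\eta=\sum_ig_iZ_i+(j/\rho_+)e_3$, so \eqref{derivatives} gives
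\[
SZ_i=\partial_ig,\qquad jSe_3=-\rho_+(g_t+g'\cdot\bn g)-G .
\]
The basis dual to $(Z_1,Z_2,e_3)$ is $(e_1,e_2,N)$, whence $e=\bn\cdot g'+N\cdot Se_3$. Since $N\cdot g_t=y_t+g'\cdot\bn h_t$, we find that $je=-\cR$ on $\Ga$. Thus $e$ vanishes identically if and only if $\cR=0$.
\end{proof}

\subsection{Regularity provided by the mean curvature}
Let $\cF$ be the expression \eqref{R} with $N\cdot G$ replaced by $-\La^+\pi+Q_0$, so that $\cR=\cF+E$. By Lemma~\ref{L_divcurl}, at each time $\cF\in C^\si$ is a smooth function of
\begin{equation}\label{variables}
(h,h_t,h_{tt})\in C^{\si+3}\times C^{\si+2}\times C^\si,\qquad\be,\ \curl\be,\ \be_t\in C^\si .
\end{equation}
The same holds for the quantities in \eqref{data} and for $(W,W_t)\in C^{\si+1}\times C^\si$.

Recall that $\La^\pm$ are classical pseudodifferential operators \cite[Chapter~7]{Ta} with the common principal symbol
\[
\la=\big(|N_0|^2|\xi|^2-\kappa^2\big)^{1/2},\qquad\kappa=\bn h_0\cdot\xi .
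\]
For $h=h_0$ and $\be=0$, the map $w\mapsto\psi$ is $\cE w=\mean w\Pi h_0+(\La^-)^{-1}\Pi w$. The function $\cF$ is affine in $h_{tt}$, and at $h=h_0$ its linear part is
\[
\cM=\rho_++\rho_-\La^+\cE .
\]
The operator $\cM-(\rho_++\rho_-)$ has order $-1$. If $\cM k=0$, then $\mean k=0$, and hence $(\rho_+\La^-+\rho_-\La^+)\cE k=0$. By positivity, $k=0$. Thus $\cM$ is invertible on each $C^\si$. It follows that there is a unique smooth $h_2$ such that $\cF$ vanishes at
\begin{equation}\label{base}
(h,h_t,h_{tt},\be,\be_t)=(h_0,h_1,h_2,\be_0,\be_1).
\end{equation}

Introduce the operators
\begin{gather*}
\cA=-M'(\cH_0)\Big(I-\frac{\bn h_0\otimes\bn h_0}{|N_0|^2}\Big):\bn{}^2,\qquad
\cK=\Big(U_0'|_\Ga+\frac{j_0\bn h_0}{\rho_-|N_0|^2}\Big)\cdot\bn+\frac{j_0}{\rho_+|N_0|^2}\La^+,\\
\cL=\cM(\partial_t+\cK)\Big(\partial_t+\frac{2\cA}{\rho_++\rho_-}\Big).
\end{gather*}
The two inequalities in \eqref{sign} say that Lemma~\ref{L_par} applies to $\cK$ and to $\cA$, respectively. Let $X^\si$ be the space of functions $k$ on $[0,T]\times\TT^2$ with $k(0)=k_t(0)=0$ and
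\[
\norm k_{X^\si}=|k|_{\si+3}+|k_t|_{\si+2}+|k_{tt}|_\si<\infty .
\]

\begin{proposition}\label{P_front}
The operator $\cL\colon X^\si\to L^\infty(0,T;C^\si)$ is invertible, with an inverse bounded uniformly in $T\le1$. If $\cF'$ is the derivative of $\cF$ with respect to $(h,h_t,h_{tt})$ at the point \eqref{base}, then
\begin{equation}\label{principal}
|\cF'(k,k_t,k_{tt})-\cL k|_\si\le CT^{1/2}\norm k_{X^\si}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P_front}]
To solve $\cL k=F$, we first solve $z_t+\cK z=\cM^{-1}F$ with $z(0)=0$. Lemma~\ref{L_par} gives $|z|_{\si+1}+|z_t|_\si\le C|F|_\si$. We then apply the lemma to the remaining factor, for $k$ with the exponent $\si+1$ and for $k_t$ with the exponent $\si$. This proves the first statement.

By integration in time and interpolation,
\begin{equation}\label{lower}
|k|_{\si+2}+|k_t|_{\si+1}\le CT^{1/2}\norm k_{X^\si}.
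\end{equation}
It suffices to compute $\cF'$ modulo terms bounded by the left side of \eqref{lower}. We denote variations by dots and drop the subscript $0$.

If $j$, $j_t$, and $h_{tt}$ are held fixed, then $\cF$ is a smooth function of $(h,h_t)\in C^{\si+2}\times C^{\si+1}$, by Lemma~\ref{L_divcurl}. Hence only the variations of these three quantities matter. They may be replaced by $Y=\cA k$, $Y_t$, and $k_{tt}$. Through $y_t$ and $\psi_t$, the last two contribute
\[
\cM k_{tt}+(1+\La^+\cE)Y_t,
\]
which is $\cM k_{tt}+2\cA k_t$ modulo lower order terms.

For the terms of first order in $Y$, we compute with principal symbols. We have $\dot w=Y/\rho_-$ and $\dot\psi=Y/(\rho_-\la)$. The relations $\dot U'=\bn\dot\psi-\dot U_3\bn h$ and $\dot U\cdot N=\dot w$ on $\Ga$ give
\[
\la\dot U_3=-\bn\cdot\dot U'=\frac{\la+i\kappa}{\rho_-|N|^2}Y .
\]
Also, $\dot g=\dot U+\nu YN/|N|^2$ and $N\cdot\dot g=Y/\rho_+$. Apart from the term with $\psi_t$,
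\[
-\dot\pi=\rho_-U'\cdot\bn\dot\psi+j\dot U_3+2\nu jY/|N|^2 .
\]
The symbols of $\rho_+N\cdot(g'\cdot\bn)\dot g$, of $-j\bn\cdot\dot g'$, and of $-\La^+\dot\pi$, acting on $Y$, are therefore
\[
iU'\cdot\xi-\frac{i\nu j\kappa}{|N|^2},\qquad
\frac{j(\la+i\kappa)}{\rho_-|N|^2}+\frac{i\nu j\kappa}{|N|^2},\qquad
iU'\cdot\xi+\frac{j(\la+i\kappa)}{\rho_-|N|^2}+\frac{2\nu j\la}{|N|^2}.
\]
Since $\rho_-^{-1}+\nu=\rho_+^{-1}$, their sum is the principal symbol of $2\cK$. Thus $\cF'$ equals
\[
\cM k_{tt}+2\cA k_t+2\cK\cA k
\]
modulo lower order terms. So does $\cL k$, because $\cM-(\rho_++\rho_-)$ has order $-1$ and $\cK k_t$ is controlled by \eqref{lower}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{T1}]
\emph{Existence.} We write
\[
h=h_0+th_1+\tfrac12t^2h_2+k,\qquad\be=\be_0+t\be_1+\zeta,
\]
where $k\in X^\si$ and $\zeta(0)=0$. Let $\mathbb B^\si$ be the ball of radius $r$ in the norm
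\[
\norm{(k,\zeta)}_{(\si)}=\norm k_{X^\si}+T^{-1/2}[\zeta]_\si .
\]
We use both $\si=s$ and $\si=s-1$. For $r$ and $T$ small, the variables \eqref{variables} stay within $C(r+T)$ of the point \eqref{base}. In particular, $W_3|_\Ga=j/\rho_->0$. We define $U$, $g$, and $\pi$ by \eqref{U}, \eqref{w}, and \eqref{gpi}, and then $(\eta,v)$ by Proposition~\ref{P_burnt}. With $\hat\be$ as in Lemma~\ref{L_cauchy}, we set
\[
\hat k=k-\cL^{-1}\cR,\qquad\hat\zeta=\hat\be-\be_0-t\be_1 .
\]

Taylor's formula for $\cF$, together with \eqref{Err} and \eqref{principal}, gives on $\mathbb B^\si$
\[
|\de\cR-\cL\de k|_\si\le C(r+T^{1/2})\norm{\de k}_{X^\si}+C[\de\zeta]_\si .
\]
Consequently,
\begin{equation}\label{contr1}
\norm{\de\hat k}_{X^\si}\le C(r+T^{1/2})\norm{\de(k,\zeta)}_{(\si)} .
\end{equation}
At $(k,\zeta)=0$ we have $|\cR|_s\le CT^{1/2}$, by the choice of $h_2$. Lemma~\ref{L_cauchy} gives $T^{-1/2}[\hat\zeta]_s\le CT^{1/2}$ on $\mathbb B^s$. It also gives
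\begin{equation}\label{contr2}
T^{-1/2}[\de\hat\zeta]_{s-1}\le CT^{1/2}\norm{\de(k,\zeta)}_{(s-1)}
\end{equation}
for two elements of $\mathbb B^{s-1}$, one of which belongs to $\mathbb B^s$.

We choose first $r$ and then $T$ small. The map $(k,\zeta)\mapsto(\hat k,\hat\zeta)$ then sends $\mathbb B^s$ into $\frac12\mathbb B^s$ and is a contraction in the norm $\norm\cdot_{(s-1)}$, in which $\mathbb B^s$ is complete. Its fixed point satisfies \eqref{beta} and $\cR=0$. Since $\mean y=0$ initially, Lemma~\ref{L_reduction} provides a solution of class $s$.

\emph{Uniqueness.} Consider a second solution of class $s$ with the same data. Suppose that it agrees with the first on $[0,t_1]$, where $0\le t_1<T$. We claim that, on $[0,t_1+\theta]$,
\begin{equation}\label{claim}
\norm{\de(k,\zeta)}_{(s-1)}+\norm{\de v}_{s-1,*}\to0\qquad\text{as }\theta\to0 .
\end{equation}
By \eqref{class}, \eqref{transport}, \eqref{derivatives}, and interpolation, the quantities
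\[
|\de h|_{s+2},\quad|\de h_t|_{s+1},\quad[\de\be]_{s-1},\quad\norm{\de\nabla\eta}_{s-1}
\]
tend to zero. In particular, Section~\ref{sec_pressure} applies to the second solution, and $\norm{\de v}_{s-1}\to0$ by \eqref{transport}. By \eqref{S}, we also have $\norm{\cQ_\eta(\de v,v+\tilde v)}_{s-1}\to0$.

Subtracting the two equations $\cR=0$, we conclude that $|\cM(t)\de h_{tt}|_{s-1}\to0$, where $\cM(t)$ is the operator $\cM$ formed with the front $h(t)$. By Lemma~\ref{L_divcurl} and \eqref{S}, it differs from $\cM$ by $O(T)$ as an operator on $C^{s-1}$. Hence $|\de h_{tt}|_{s-1}\to0$. It follows that $|\de g_t|_{s-1}+\norm{\de G}_{s-1}\to0$, and \eqref{derivatives} gives \eqref{claim}.

The first solution lies in $\frac12\mathbb B^s$ and satisfies \eqref{set} with the right sides halved. For small $\theta$, the second one therefore lies in $\mathbb B^{s-1}$ and satisfies \eqref{set} with $\si=s-1$ on $[0,t_1+\theta]$. All our estimates remain valid on this shorter interval, and both solutions are fixed points there. By \eqref{contr1} and \eqref{contr2}, they coincide on $[0,t_1+\theta]$. Hence they coincide on $[0,T]$.
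\end{proof}

\section{The Darrieus--Landau instability}

\begin{proof}[Proof of Theorem~\ref{T2}]
After rescaling time, we may assume that $m_0=\rho_+$. For the planar flame we then have $h=-t$ and $\nabla\eta=I$. We take $\be=0$ and $h=-t+k$ on $(-\infty,T_*]$. Every characteristic of $D$ now starts on $\Ga$, so \eqref{burnt} requires no initial data. Put
\[
\norm k_{[c]}=\sup_{t\le T_*}e^{-ct}\big(|k(t)|_{s+3}+|k_t(t)|_{s+2}+|k_{tt}(t)|_s\big).
\]
Let $k_*=e^{\ga t}\cos(\xi_0\cdot x')$, and consider the ball $\norm{k-k_*}_{[\ga]}\le1$. The constants below do not depend on $T_*$, provided that $-T_*$ is large.

On this ball, $g$, $g_t$, and $\bn\pi$ are $O(e^{\ga t})$ in $C^s$. If $\norm{v(t)}_{s,*}\le Re^{\ga t}$, then $\cD(t)\le C_Re^{\ga t}$ by \eqref{derivatives}. Thus \eqref{flat} and \eqref{transport} give
\[
\norm{\hat v(t)}_{s,*}\le Ce^{\ga t}+C_Re^{2\ga t}.
\]
They also show that $v\mapsto\hat v$ has Lipschitz constant at most $C_Re^{\ga T_*}$ in the norm with the weight $e^{-\ga t}$. Therefore \eqref{burnt} has a solution, which is a Lipschitz function of $k$. By \eqref{flat}, $e^{-2\ga t}G_1$ is a bounded and Lipschitz function of $k$ on the ball.

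We next linearize. With $Y=\mu\La^2k$ and $\dot w=k_t+Y/\rho_-$, we have
\[
\dot\psi=\La^{-1}\Pi\dot w-\nu m_0\Pi k,\qquad\dot U|_\Ga=(\bn\La^{-1}\Pi\dot w,\dot w).
\]
Hence \eqref{gpi} gives
\[
\bn\cdot\dot g'=-\La\dot w+\nu m_0\La^2k,\qquad-\La\dot\pi=\rho_-\Pi\dot w_t+m_0\La\dot w+2\nu m_0\La Y .
\]
The linear part of $\cR$ is $\rho_+k_{tt}+Y_t-m_0\bn\cdot\dot g'-\La\dot\pi$. This is the Fourier multiplier $P(\partial_t,\xi)$ from \eqref{dispersion} applied to $k$, if we set $P(\partial_t,0)=\rho_+\partial_t^2$. We conclude that
\[
\cR=Pk+\mathcal N(k),
\]
where $e^{-2\ga t}\mathcal N$ is bounded and Lipschitz from the ball to $L^\infty_tC^s$.

We claim that $\norm{P^{-1}F}_{[2\ga]}\le C|e^{-2\ga t}F|_s$. The operator $P$ differs from
\[
(\partial_t+\La)\big((\rho_++\rho_-)\partial_t+2\mu\La^2\big)
\]
by a linear combination of $\La\partial_t$ and $\La^2$ on functions of mean zero. On functions with frequencies $|\xi|\ge K$, where $K$ is large, the claim thus follows from \eqref{kernel} and a Neumann series. Each of the finitely many remaining modes solves an ordinary differential equation whose characteristic roots have real part at most $\ga$. This proves the claim.

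Since $Pk_*=0$ and $\norm\cdot_{[\ga]}\le e^{\ga T_*}\norm\cdot_{[2\ga]}$, the map $k\mapsto k_*-P^{-1}\mathcal N(k)$ is a contraction of the ball. Its fixed point satisfies $\cR=0$ and $\norm{k-k_*}_{[2\ga]}\le C$. The mean of $y$ is constant and tends to zero as $t\to-\infty$. Lemma~\ref{L_reduction} concludes the proof.
\end{proof}

\section{The Michelson--Sivashinsky limit}

\begin{proof}[Proof of Theorem~\ref{T3}]
Here $\nu=\ep$, and we may take $\be=0$. We use the unknowns $H$ and $Y$ defined by
\[
h=-(1+\ep)t+\ep H,\qquad y=\ep^2Y,\qquad\mean Y=0 .
\]
Their initial values are fixed by the data. We treat $H$ and $Y$ as independent, and we use $w=y-\ep j$ in \eqref{U}. By Lemma~\ref{L_reduction}, it suffices to solve
\begin{equation}\label{two}
h_t=y-(1+\ep)j,\qquad\Pi\cR=0 .
\end{equation}
On $[0,\tau_0/\ep]$ we use the norm
\begin{equation}\label{MSnorm}
|H|_{s+3}+|H_t|_{s+2}+\ep^{-1}|H_t|_{s+1}+|Y|_{s+1}+|Y_t|_s .
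\end{equation}
We write $\cO(\ep^l)$ for a function of $(H,Y)$ whose norm and Lipschitz constant are at most $C\ep^l$ on a ball of fixed radius for \eqref{MSnorm}.

\emph{The fresh gas.} In the norm $|\cdot|_{s+1}+|\partial_t\cdot|_s$ we have
\begin{equation}\label{jexp}
j=1+\ep^2\big(\tfrac12|\bn H|^2-\ell\Delta H\big)+\cO(\ep^4),\qquad w=-\ep+\ep^2Y+\cO(\ep^3).
\end{equation}
The constant part $-\ep$ of $w$ produces exactly $U=-\ep e_3$ and $\psi=-\ep^2\Pi H$. We apply Lemma~\ref{L_divcurl} to the rest of $w$, using $\bn h=\ep\bn H$ and $H_t=\cO(\ep)$. This gives
\[
U|_\Ga=-\ep e_3+\ep^2(\bn\La^{-1}Y,Y)+\cO(\ep^3),\qquad\psi_t=\ep^2\La^{-1}Y_t+\cO(\ep^3).
\]
Since $h_t=-(1+\ep)+\cO(\ep^2)$, the formulas \eqref{gpi} become
\begin{equation}\label{gexp}
g=\ep^2(\bn\La^{-1}Y-\bn H,Y)+\cO(\ep^3),\qquad\Pi\pi=-\ep^2(\La^{-1}Y_t+Y)+\cO(\ep^3).
\end{equation}
The remainders are measured in $C^{s+1}$, and the expansion of $g$ may be differentiated once in time in $C^s$.

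\emph{The burnt gas.} We solve \eqref{burnt} in the set
\[
\norm{v(t)}_{s,*}\le R\ep^2e^{K\ep t}.
\]
Below, $C$ does not depend on $R$ and $K$, the constant $C'$ may depend on them, and $\ep$ is small in terms of both. The initial and boundary values of $\nabla\eta-I$ are $O(\ep)$. Hence \eqref{derivatives} and \eqref{flat} give
\[
\cD(t)\le C\ep\big(1+RK^{-1}e^{K\ep t}\big),\qquad\norm{G_1(t)}_{s,*}\le C\ep^3\big(1+RK^{-1}e^{K\ep t}\big).
\]
By \eqref{kernel}, the main part $\nabla e^{-x_3\La}\pi$ of $G$ decays exponentially in $x_3$, and so does its vertical derivative. Its contribution to \eqref{char} is therefore $\cO(\ep^2)$, uniformly in time. We obtain
\[
\norm{\hat v(t)}_{s,*}\le C\ep^2\big(1+RK^{-1}e^{K\ep t}\big),
\]
so the set is preserved if $R$ and $K$ are large.

Next, let $d=\sup_te^{-K\ep t}\norm{\de v(t)}_{s,*}$, and let $\varrho$ be the norm \eqref{MSnorm} of $\de(H,Y)$. Then
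\[
\de\cD(t)\le C\ep\varrho+C(K\ep)^{-1}e^{K\ep t}d,\qquad
\norm{\de G_1(t)}_{s,*}\le C'\ep^3\varrho+C\ep K^{-1}e^{K\ep t}d .
\]
The distance between the images is thus at most $C'\ep^2\varrho+CK^{-1}d$. For $K$ large, \eqref{burnt} has a solution on the whole interval, with $v=\cO(\ep^2)$ and $G_1=\cO(\ep^3)$. In particular, $N\cdot G|_\Ga=-\La\pi+\cO(\ep^3)$ in $C^s$.

\emph{Closing the estimates.} By \eqref{R}, \eqref{jexp}, and \eqref{gexp}, the system \eqref{two} reads
\begin{equation}\label{reduced}
\begin{aligned}
H_t-\ep\ell\Delta H&=\ep\big(Y-\tfrac12|\bn H|^2+\cO(\ep)\big),\\
Y_t+\La Y&=\tfrac12\La^2H+\cO(\ep).
\end{aligned}
\end{equation}
The first remainder is measured in $|\cdot|_{s+1}+|\partial_t\cdot|_s$, and the second has mean zero and is measured in $|\cdot|_s$. Set $Y_*=Y(0)-\frac12\La f(0)$ and
\[
H^a=f(\ep t)+\ep\La^{-1}(1-e^{-t\La})Y_*,\qquad Y^a=\tfrac12\La f(\ep t)+e^{-t\La}Y_* .
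\]
This pair has the correct initial values and is bounded in the norm \eqref{MSnorm}. By \eqref{MS}, it solves \eqref{reduced} up to errors of the size of the remainders. For $(k,z)=(H-H^a,Y-Y^a)$ we therefore get
\begin{equation}\label{error}
k_t-\ep\ell\Delta k=\ep(z-\bn H^a\cdot\bn k+F_0),\qquad z_t+\La z=\tfrac12\La^2k+F_1,
\end{equation}
with zero initial data, where $F_0=-\frac12|\bn k|^2+\cO(\ep)$ and $F_1=\cO(\ep)$. The value $F_0(0)$ depends only on the data and is $O(\ep)$ in $C^{s+2}$.

Regard $F_0$ and $F_1$ as given, and put the weight $e^{-K_1\ep t}$, with $K_1\ge1$, in all the norms. By \eqref{kernel},
\[
|z|_{s+1}+|z_t|_s\le C(|k|_{s+2}+|F_1|_s).
\]
Again by \eqref{kernel}, the operator $\ep(\partial_t-\ep\ell\Delta)^{-1}$ has norm at most $C(K_1+4^l)^{-1}$ on the $l$-th dyadic block. We apply this to $k$ and to $k_t$, noting that $k_t(0)=\ep F_0(0)$, and find
\begin{align*}
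&|k|_{s+3}+|k_t|_{s+2}+K_1^{1/2}\big(|k|_{s+2}+|k_t|_{s+1}\big)\\
&\qquad\le C\big(|k|_{s+2}+|k_t|_{s+1}+|F_0|_{s+1}+|\partial_tF_0|_s+K_1^{1/2}|F_0(0)|_{s+2}+|F_1|_s\big).
\end{align*}
We fix $K_1$ large, independently of $\ep$, so that the first two terms on the right are absorbed. The same inequalities solve the linear system by iteration, and its first equation then bounds $\ep^{-1}|k_t|_{s+1}$. Removing the weight costs the factor $e^{K_1\tau_0}$. Thus the solution operator of \eqref{error} is bounded into \eqref{MSnorm}, uniformly in $\ep$.

On a ball of radius $C_2\ep$, the term $|\bn k|^2$ has norm $O(\ep^2)$ and Lipschitz constant $O(\ep)$. For $C_2$ large and $\ep$ small, \eqref{error} therefore defines a contraction of this ball. Its fixed point solves \eqref{two} and satisfies $|H-f(\ep t)|_{s+3}\le C\ep$, which is \eqref{MSerror}.
\end{proof}

\end{document}
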